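\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand\BR{\mathbb{R}}
\newcommand\BH{\mathbb{H}}
\newcommand\BS{\mathbb{S}}
\newcommand\e{\mathrm{e}}
\newcommand\One{\mathbf{1}}
\newcommand\hg{\hat g}
\newcommand\hn{\hat\nabla}
\newcommand\OV{\overline}
\newcommand\Rm{\mathrm{Rm}}

\title[Bounded harmonic coordinates]
{Bounded harmonic coordinates on manifolds\\ of almost constant negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A complete simply connected Riemannian manifold with sectional curvature sufficiently close
to $-1$ admits a diffeomorphism onto the Euclidean unit ball whose components are harmonic.
This answers a question of H.~Wu for such manifolds. On the same manifolds, every harmonic
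function is a locally uniform limit of bounded ones.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a complete simply connected Riemannian manifold of dimension $n$, with
sectional curvature $K\leq -1$ and Laplace--Beltrami operator
$\Delta=\operatorname{div}\nabla$. In 1983 H.~Wu \cite[p.~139]{Wu} asked whether there are
$n$ bounded harmonic functions that form a global system of coordinates on $M$. For $n=2$
the uniformisation theorem provides them. Our aim is to show that they exist in every
dimension $n\geq3$ when
\begin{equation}\label{f: pinching}
-1-\varepsilon\leq K\leq -1,
\end{equation}
where $\varepsilon>0$ depends only on $n$.

Greene and Wu \cite{GW} embedded every noncompact Riemannian manifold in $\BR^{2n+1}$ by
harmonic functions, in general unbounded. When $K$ lies between two negative constants,
Anderson \cite{An} and Sullivan \cite{Su} solved the Dirichlet problem at infinity, and
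Anderson and Schoen \cite{AS} identified the Martin boundary; see also \cite{Anc}. These
results produce many bounded harmonic functions, but give no control on their Jacobians. The
obvious attempt is to extend harmonically a homeomorphism from the sphere at infinity onto
$\BS^{n-1}$. However, even on the Euclidean ball such an extension may fail to be injective
if $n\geq3$ \cite{La}. We refer to \cite{ATU} for a discussion of Wu's question. A negative
answer to its holomorphic counterpart, for a negatively pinched K\"ahler threefold, appears in
the recent preprint \cite{O}.

We know of no earlier result that derives bounded harmonic coordinates in dimension $n\geq3$
from bounds on the sectional curvature alone. For $\varepsilon$ small enough we establish
that:
\begin{enumerate}
\item[(i)] there is a diffeomorphism of $M$ onto the open unit ball of $\BR^n$ with harmonic
components, and it extends to a homeomorphism between the geometric compactification $\OV M$
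and the closed ball;
\item[(ii)] bounded harmonic functions are dense among all harmonic functions, for
locally uniform convergence.
\end{enumerate}
These are Theorems~\ref{t: coordinates} and~\ref{t: Runge}. Nothing is assumed about the
derivatives of the curvature, and $K$ need not tend to a constant at infinity. In particular,
the results apply to the universal covers of the sufficiently pinched manifolds of Gromov and
Thurston \cite{GT}, which, by Tukia's theorem \cite{Tu}, are not even quasi-isometric to the
hyperbolic space $\BH^n$. We do not decide Wu's question for arbitrary pinching, or without a
lower curvature bound. Our value of $\varepsilon$ comes from compactness arguments and is not
explicit.

Let us explain why (i) does not follow from a direct perturbation argument. On $\BH^n$, at
distance $r$ from the origin, the harmonic extension of the identity of $\BS^{n-1}$ has
tangential derivatives of size $\e^{-r}$. Its radial derivative is only of size $\e^{-2r}$
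($r\e^{-2r}$ if $n=3$). An error of size $\varepsilon\e^{-r}$ may therefore annihilate the
Jacobian. Moreover, \eqref{f: pinching} allows the tangential derivatives in different
directions to differ by factors exponential in $r$.

We proceed as follows. We smooth the metric by the Ricci flow, and let $F$ be the
$g$-harmonic extension of the angular map $\Theta$ of the smoothed metric. We compare $F$ with
$(1-v)\Theta$, where $v$ is essentially the Green potential of $|d\Theta|^2$. The comparison is
made separately for each linear combination $f$ of the components of $\Theta$, with an error
that is small relative to $|df|+v$. In this respect the argument is akin to the transformation
theorems for harmonic splitting maps in \cite{CN,CJN}. Since $df$ is tangential and $v$
decreases radially at a definite rate, no nontrivial combination of the components of $F$ can
have a critical point near infinity.

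Statement (ii) is dual to a unique continuation property: a function that is harmonic near
infinity, and is negligible there compared with the Green function, vanishes near infinity.
Mazzeo \cite{Ma} and Vasy and Wunsch \cite{VW} excluded superexponentially decaying
eigenfunctions, the latter for arbitrary pinching when all derivatives of the curvature are
bounded. For (ii) one has to reach the exact threshold of decay.

Section~\ref{s: prelim} collects some potential theory and introduces the smoothed metric.
The coordinates are constructed in Section~\ref{s: coordinates}, and the density theorem is
proved in Section~\ref{s: Runge}.

Throughout, $n\geq3$ and \eqref{f: pinching} holds with $\varepsilon\leq1$. The positive
constants $C$ and $c$, and those implicit in the symbol $O$, may change from line to line.
They depend only on $n$, unless further dependence is indicated.

\section{Preliminaries}\label{s: prelim}

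\subsection{Potential theory}
We write $d(x,y)$ for the distance, $P_t$ for the heat semigroup, $G(x,y)$ for the Green
function of $g$, and $G\varphi=\int_0^\infty P_t\varphi\,dt$ for the Green potential of
$\varphi$. Comparison with the spaces of curvature $-1$ and $-2$ gives
\begin{equation}\label{f: Green}
G(x,y)\leq C\e^{-(n-1)d(x,y)}\ \text{ if } d(x,y)\geq1,
\qquad G(x,y)\geq c\ \text{ if } d(x,y)\leq1 .
\end{equation}
If $w\geq0$ is smooth and $\Delta w\leq\lambda w$ for some real $\lambda$, then
$P_tw\leq\e^{\lambda t}w$. Applied to $w=\cosh\big(b\,d(x,\cdot)\big)$, this yields
\begin{equation}\label{f: moments}
P_t\big(\e^{b\,d(x,\cdot)}\big)(x)\leq C_b\qquad(0<t\leq1,\ b>0).
\end{equation}

For a unit speed geodesic ray $\gamma$, let $\Gamma_\theta(\gamma)$ be the open cone of the
points that are seen from $\gamma(0)$ at an angle less than $\theta$ from $\gamma$. We need
the Harnack inequalities at infinity of Anderson and Schoen \cite[\S\S4--5]{AS}; see also
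\cite[Chapter~II]{SY}. Suppose that $u_1$ and $u_2$ are positive and harmonic in
$\Gamma_{\pi/4}(\gamma)$, are continuous on its closure in $\OV M$, and vanish at the points at
infinity of this closure. Then, for all $x$ in $\Gamma_{\pi/8}(\gamma)$ with
$d(\gamma(0),x)\geq1$,
\begin{gather}
u_1(x)\leq C\,\e^{-c\,d(\gamma(0),x)}\,u_1(\gamma(1)),\label{f: Carleson}\\
C^{-1}\,\frac{u_1(\gamma(1))}{u_2(\gamma(1))}\leq\frac{u_1(x)}{u_2(x)}
\leq C\,\frac{u_1(\gamma(1))}{u_2(\gamma(1))}.\label{f: BHP}
\end{gather}

Fix a point $o$ in $M$. By \cite[\S6]{AS}, as $y$ tends to a point $\xi$ at infinity,
$G(x,y)/G(o,y)$ converges locally uniformly in $x$ to a jointly continuous kernel $k(x,\xi)$.
The harmonic functions that are continuous on $\OV M$ are those of the form
\begin{equation}\label{f: Poisson}
x\mapsto\int k(x,\xi)\,\psi(\xi)\,d\omega(\xi),
\end{equation}
where $\psi$ is continuous on the sphere at infinity and $\omega$ is the harmonic measure seen
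from $o$. The measure $\omega$ has full support \cite{Su}.

\subsection{Smoothing the metric}
The use of the Ricci flow to regularise a metric while keeping its pinching is well known;
see \cite{Ka}. We need a version in which the derivative of the curvature becomes small.

\begin{lemma}\label{l: smoothing}
For every $\delta$ in $(0,1/2)$ there exists $\varepsilon=\varepsilon(n,\delta)>0$ such that,
if \eqref{f: pinching} holds, then $M$ carries a smooth complete metric $\hg$ with
\[
|g-\hg|+|\hn g|\leq\delta,\qquad |\hat K+1|\leq\delta,\qquad|\hn\widehat{\Rm}|\leq\delta .
\]
\end{lemma}

\begin{proof}
By Shi's theorem \cite{Sh}, there is a complete Ricci flow $g(t)$, $0\leq t\leq T=T(n)$, with
$g(0)=g$ and $|\nabla^j\Rm|\leq Ct^{-j/2}$ for $j=0,1,2$. Set $\lambda(t)=1+2(n-1)t$, and let
$Z$ be the difference between $\Rm$ and the tensor of constant curvature $-1/\lambda(t)$ built
from $g(t)$. In an evolving orthonormal frame, $\Rm$ satisfies
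$(\partial_t-\Delta)\Rm=Q(\Rm)$ with $Q$ quadratic, and so does the latter tensor. Hence
$(\partial_t-\Delta)|Z|^2\leq C|Z|^2$. The maximum principle for bounded subsolutions gives
$|Z|\leq C\varepsilon$ on $M\times[0,T]$.

Landau's inequality along geodesics now shows that
\[
|\nabla\Rm|^2=|\nabla Z|^2\leq C\sup|Z|\,\sup|\nabla^2Z|\leq C\varepsilon/t .
\]
Thus the time derivative of $g(t)/\lambda(t)$ is $O(\varepsilon)$, and that of its Levi-Civita
connection is $O(\sqrt{\varepsilon/t})$. The metric $\hg=g(T)/\lambda(T)$ satisfies the
required bounds with $C\sqrt\varepsilon$ in place of $\delta$.
\end{proof}

From now on $\delta$ is smaller than a constant depending only on $n$, which we shall decrease
finitely many times. The symbols $\Delta$, $\nabla$, $G$ and the word ``harmonic'' always refer
to $g$. For every smooth function $w$,
\begin{equation}\label{f: two metrics}
|\nabla^2w-\hn^2w|\leq C\delta\,|dw|,\qquad
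|\Delta w-\hat\Delta w|\leq C\delta\,\big(|\hn^2w|+|dw|\big).
\end{equation}

Identify $M$ with $\BR^n$ by $\hg$-normal coordinates centred at an arbitrary point. The Jacobi
equation and its derivative with respect to the initial velocity show that, on each fixed
ball, $\hg$ tends to the hyperbolic metric in $C^1$ as $\delta\to0$, uniformly in $M$ and in
the centre. By Lemma~\ref{l: smoothing}, so does $g$. Therefore the interior $W^{2,p}$ estimates
and the local Harnack inequality hold with uniform constants. In particular,
\begin{equation}\label{f: gradient}
|dw(x)|\leq C\sup_{B(x,1)}\big(|w|+|\Delta w|\big).
\end{equation}
Also, along a sequence of manifolds with $\delta\to0$, functions that are locally bounded
together with their Laplacians have a subsequence converging in $C^1_{\rm loc}$ to a function on
$\BH^n$.

\subsection{Barriers}
Let $r$ be the $\hg$-distance from $o$, and set $s=\cosh r$, a smooth function on $M$. By the
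Hessian comparison theorem,
\begin{equation}\label{f: Hess r}
\hn^2r=\coth r\,(\hg-dr^2)+O(\delta)\qquad(r>0).
\end{equation}
Together with \eqref{f: two metrics}, this gives
\begin{equation}\label{f: Hess s}
\nabla^2s=s\,g+O(\delta s),\qquad|ds|=\big(1+O(\delta)\big)\sinh r .
\end{equation}
For $1/2\leq\beta\leq3/2$ we deduce, since $n\geq3$, that
\[
\Delta s^{-\beta}\leq\big(\beta(\beta+1-n)+C\delta\big)s^{-\beta}\leq-\tfrac12\,s^{-\beta}.
\]
Consequently
\begin{equation}\label{f: barrier}
P_t\,s^{-\beta}\leq\e^{-t/2}s^{-\beta},\qquad G s^{-\beta}\leq2s^{-\beta}
\qquad(1/2\leq\beta\leq3/2).
\end{equation}

\section{Harmonic coordinates}\label{s: coordinates}

The main result of the paper is the following.

\begin{theorem}\label{t: coordinates}
For every $n\geq3$ there exists $\varepsilon>0$ with the following property. If $M$ is a
complete simply connected Riemannian $n$-manifold satisfying \eqref{f: pinching}, then there is
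a diffeomorphism $F$ of $M$ onto the open unit ball of $\BR^n$ whose components are harmonic.
Furthermore, $F$ extends to a homeomorphism of $\OV M$ onto the closed unit ball.
\end{theorem}

Let $(r,\Theta):M\setminus\{o\}\to(0,\infty)\times\BS^{n-1}$ be the polar coordinates of $\hg$
at $o$. Given a unit vector $\nu$ in $\BR^n$, we set
\[
f=\langle\Theta,\nu\rangle,\qquad a=|df|_{\hg},\qquad E=|d\Theta|^2_{\hg}.
\]
Thus $\partial_rf=0$, and $E$ is the sum of the functions $a^2$ as $\nu$ runs over an orthonormal
basis. All the estimates below are uniform in $\nu$. The proof of the theorem rests on three
lemmas. The point of the first is that its error terms involve $a$, which may be much smaller
than $\sqrt E$.

\begin{lemma}\label{l: angular}
The following hold on $\{r\geq1\}$:
\begin{enumerate}
\item[(i)] $a=\sqrt{1-f^2}\;\e^{O(\delta r)}/\sinh r$ and $E=(n-1)\,\e^{O(\delta r)}/\sinh^2r$;
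\item[(ii)] $|d\log(E\sinh^2r)|\leq C\delta$, and $|d(a\sinh r)|\leq C(E+\delta a)\sinh r$
wherever $a>0$;
\item[(iii)] $|\Delta f+fE|\leq C\delta\,(a+E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\hg=dr^2+h_r$, where $h_r$ is a metric on $\BS^{n-1}$. Let $D$ be the Levi-Civita
connection of $h_r$ and $\sigma$ the round metric. Norms of tensors on $\BS^{n-1}$ are taken
with respect to $h_r$. The family $h_r/\sinh^2r$ extends smoothly to $r=0$, where it equals
$\sigma$. By \eqref{f: Hess r}, the shape operator of the spheres is $U=\coth r\,I+W$, with
$|W|\leq C\delta$. Since $\partial_rh_r=2h_r(U\cdot,\cdot)$,
\begin{equation}\label{f: distortion}
\e^{-C\delta(r-\lambda)}\,\frac{h_\lambda}{\sinh^2\lambda}\leq\frac{h_r}{\sinh^2r}
\leq\e^{C\delta(r-\lambda)}\,\frac{h_\lambda}{\sinh^2\lambda}\qquad(0<\lambda\leq r).
\end{equation}
Letting $\lambda\to0$ we obtain (i).

We claim that the tensor $\partial_rD$ satisfies
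\begin{equation}\label{f: connection}
|\partial_rD|\leq C\delta\qquad(r>0).
\end{equation}
The formula for the variation of a Levi-Civita connection gives $|\partial_rD|\leq C|DW|$.
Let $Z$ be the difference between the curvature tensor of $\hg$ and the tensor of constant
curvature $-1$, and set $Y=Z(\cdot,\partial_r)\partial_r$. The Riccati equation for $U$ reads
\[
\partial_rW+2\coth r\;W+W^2+Y=0 .
\]
By Lemma~\ref{l: smoothing}, $|DY|\leq C\big(|\hn Z|+|Z||U|\big)\leq C\delta\coth r$. We apply
$D$ to the equation. Both $D(W^2)$ and $\partial_r(DW)-D(\partial_rW)$ are $O(\delta|DW|)$, so
\[
\partial_r(DW)=-2\coth r\;DW+O\big(\delta|DW|+\delta\coth r\big).
\]
The tensor $DW$ has one upper and two lower indices. Hence the variation of $h_r$ contributes
$(-\coth r+O(\delta))|DW|$ to the derivative of its norm. For small $\delta$ we get
\[
\partial_r|DW|\leq\coth r\,\big(-2|DW|+C\delta\big)
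\]
for almost every $r$. As $W$ is smooth up to $r=0$, we have $\sinh^2r\,|DW|\to0$ when $r\to0$.
Multiplying by $\sinh^2r$ and integrating, we find that $|DW|\leq C\delta$. This proves
\eqref{f: connection}.

Now regard $f$ as a fixed function on $\BS^{n-1}$, and set $T_r=Ddf+f\sigma$. The round Hessian
of $f$ is $-f\sigma$, so $T_r\to0$ as $r\to0$. By \eqref{f: connection},
$|\partial_rT_r|\leq C\delta a$. We integrate along a radius and use \eqref{f: distortion},
first for covariant $2$-tensors and then for $df$:
\[
\begin{aligned}
|T_r|&\leq C\delta\int_0^r a(\lambda)\,\frac{\sinh^2\lambda}{\sinh^2r}\,
\e^{C\delta(r-\lambda)}\,d\lambda\\
&\leq C\delta\,a(r)\int_0^r\frac{\sinh\lambda}{\sinh r}\,\e^{C\delta(r-\lambda)}\,d\lambda
\leq C\delta\,a(r).
\end{aligned}
\]
Since $\partial_rf=0$, the tangential part of $\hn^2f$ is $Ddf$. Moreover,
$\hn^2f(\partial_r,\partial_r)=0$, and $\hn^2f(\partial_r,X)=-df(UX)$ for tangential $X$.
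Therefore
\begin{equation}\label{f: Hess f}
\hn^2f=-f\,\Theta^*\sigma-\coth r\,(df\otimes dr+dr\otimes df)+O(\delta a).
\end{equation}
The form $\Theta^*\sigma$ is nonnegative and its $\hg$-trace is $E$. Taking traces and using
\eqref{f: two metrics} gives (iii).

Finally, \eqref{f: Hess f} implies that
\[
\tfrac12\,d(a^2)=-f\,\Theta^*\sigma(\hn f,\cdot)-a^2\coth r\,dr+O(\delta a^2).
\]
Division by $a$ gives the second estimate in (ii). If instead we sum over an orthonormal basis
of vectors $\nu$, the first term on the right disappears, because $\sum f^2=1$. This gives the
first estimate in (ii).
\end{proof}

Fix a smooth function $\chi$ of $r$, with values in $[0,1]$, which vanishes for $r\leq1$ and
equals $1$ for $r\geq2$. Define on all of $M$
\[
q=\chi E+1-\chi,\qquad v=Gq,\qquad A=\chi\,a\tanh r .
\]
By Lemma~\ref{l: angular},
\begin{equation}\label{f: q}
c\,s^{-2-C\delta}\leq q\leq Cs^{-3/2},\qquad|d\log q|\leq C,\qquad A\leq Cs^{-1/2}.
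\end{equation}

\begin{lemma}\label{l: potentials}
The following hold:
\begin{enumerate}
\item[(i)] $c\,q\leq v\leq Cs^{-3/2}$ and $|dv|\leq Cv$;
\item[(ii)] $GA\leq C(A+v)$;
\item[(iii)] for all $R\geq2$ and $\eta>0$ there exists $R'=R'(n,R,\eta)>R$ such that, if
$\delta\leq1/R'$, then $G\One_{\{r\leq R\}}\leq\eta v$ on $\{r\geq R'\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The upper bound for $v$ in (i) follows from \eqref{f: q} and \eqref{f: barrier}. The lower
bound follows from \eqref{f: Green} and \eqref{f: q}, by integrating over a unit ball. Thus $v$
is a positive solution of $\Delta v+(q/v)v=0$, with $q/v$ bounded. Harnack's inequality and
\eqref{f: gradient} give $|dv|\leq Cv$.

Next we prove (ii). The function $As=\chi a\sinh r$ is nonnegative and locally Lipschitz. By
Lemma~\ref{l: angular}~(ii), $|d(As)|\leq C(q+\delta A)s$ wherever it is positive. Let $x,y\in M$
and $\ell=d(x,y)$. Since $\log q$ and $\log s$ are uniformly Lipschitz, Gronwall's lemma on the
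geodesic from $x$ to $y$ gives
\[
A(y)s(y)\leq\e^{C\delta\ell}A(x)s(x)+C\e^{C\ell}q(x)s(x).
\]
Now $\e^{C\delta\ell}\leq1+\delta\e^{C\ell}$, whence
\[
A(y)\leq A(x)\,\frac{s(x)}{s(y)}+C\big(\delta A(x)+q(x)\big)\e^{C\ell}.
\]
We integrate against the heat kernel with pole at $x$. By \eqref{f: moments} and
\eqref{f: barrier} with $\beta=1$,
\[
P_tA\leq(\e^{-t/2}+C\delta)A+Cq\qquad(0<t\leq1).
\]
For small $\delta$ we have $\e^{-1/2}+C\delta\leq2/3$, and so
\[
GA=\int_0^1P_tA\,dt+G(P_1A)\leq C(A+q)+\tfrac23\,GA+Cv .
\]
By \eqref{f: q} and \eqref{f: barrier}, $GA$ is finite. As $q\leq Cv$, (ii) follows.

To prove (iii), set $\psi=(r-1)\e^{-\beta r}$ on $\{r\geq1\}$, where $\beta=n-1+C_1\delta$. Then
\[
\Delta\psi=\big[\beta(r-1)\big(\beta|dr|^2-\Delta r\big)+O(1)\big]\e^{-\beta r}.
\]
Here $|dr|^2=1+O(\delta)$ and $\Delta r=(n-1)\coth r+O(\delta)$. If $C_1=C_1(n)$ is large
enough, then $\beta|dr|^2-\Delta r\geq-C\e^{-2r}$ and, by \eqref{f: q}, $\e^{-\beta r}\leq Cq$.
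Thus $-\Delta\psi\leq Cq$. Since $\psi$ vanishes for $r=1$ and at infinity, the maximum principle
gives $\psi\leq Cv$. On the other hand, by \eqref{f: Green},
\[
G\One_{\{r\leq R\}}\leq C_R\,\e^{-(n-1-C\delta)r}\qquad(r\geq R+2).
\]
On the sphere $r=R'$ the ratio $G\One_{\{r\leq R\}}/v$ is therefore at most
$C_R\,\e^{C\delta R'}/(R'-1)$. This is less than $\eta$ if $R'$ is large and $\delta R'\leq1$.
The function $\eta v-G\One_{\{r\leq R\}}$ is superharmonic on $\{r>R'\}$ and tends to $0$ at
infinity, so it is nonnegative there.
\end{proof}

\begin{lemma}\label{l: monotone}
There exists $R_0=R_0(n)$ such that, if $\delta$ is small enough, then $\partial_rv\leq-v$ on
$\{r\geq R_0\}$.
\end{lemma}

\begin{proof}
Suppose that $r(p)\geq2$, and let $\gamma_p$ be the $g$-geodesic ray issuing from $p$ in the
direction of $\nabla s$. We first show that
\begin{equation}\label{f: decay}
v(\gamma_p(\tau))\leq C\e^{-c\tau}v(p)\qquad(\tau\geq1).
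\end{equation}
Set $\Gamma=\Gamma_{\pi/4}(\gamma_p)$. Along the geodesic from $p$ to a point $y$ of $\Gamma$ we
have $s'(0)\geq0$ and, by \eqref{f: Hess s}, $s''\geq s/4$. Hence this geodesic stays in
$\{r\geq2\}$, and
\[
s(y)\geq s(p)\cosh\big(d(p,y)/2\big).
\]
By Lemma~\ref{l: angular}~(ii),
\[
q(y)\leq Cq(p)\,\frac{s(p)^2}{s(y)^2}\,\e^{C\delta d(p,y)}\leq Cq(p)\,\frac{s(p)}{s(y)}
\qquad(y\in\Gamma).
\]
It follows from \eqref{f: barrier} that $G(q\One_\Gamma)\leq Cv(p)s(p)/s$, which is at most
$C\e^{-\tau/2}v(p)$ at $\gamma_p(\tau)$. The remainder $G(q\One_{M\setminus\Gamma})$ is positive,
continuous, harmonic in $\Gamma$, and dominated by $v$. By \eqref{f: Carleson}, its value at
$\gamma_p(\tau)$ is at most $C\e^{-c\tau}v(\gamma_p(1))\leq C\e^{-c\tau}v(p)$. This proves
\eqref{f: decay}.

Suppose now that the lemma is false. Then there are manifolds $M_j$ with $\delta_j\to0$, and
points $x_j$ with $r(x_j)\to\infty$ and $\partial_rv(x_j)>-v(x_j)$. We use $\hg$-normal
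coordinates centred at $x_j$, and pass to subsequences. The metrics converge in
$C^1_{\rm loc}$ to that of $\BH^n$.

By \eqref{f: Hess s}, $s/s(x_j)$ converges in $C^1_{\rm loc}$ to a positive function $s_\infty$
with $\nabla^2s_\infty=s_\infty g_{\BH^n}$ and $|ds_\infty|=s_\infty$. In the hyperboloid model
such a function is the restriction of a null linear form. We may therefore choose upper
half-space coordinates $(y,t)\in\BR^{n-1}\times(0,\infty)$ in which $s_\infty=1/t$ and the base
point is $(0,1)$. The vector fields $\partial_r$ and $\nabla s/|\nabla s|$ converge to
$-t\partial_t$.

By Lemma~\ref{l: angular}~(ii), $q/q(x_j)\to t^2$ locally uniformly. By
Lemma~\ref{l: potentials}~(i), we may assume that $q(x_j)/v(x_j)\to\kappa\in[0,\infty)$ and that
$v/v(x_j)$ converges in $C^1_{\rm loc}$ to a positive function $v_\infty$. Then
\[
-\Delta v_\infty=\kappa t^2,\qquad v_\infty(0,1)=1,\qquad\partial_tv_\infty(0,1)\leq1 .
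\]
The Christoffel symbols converge locally uniformly, so the rays $\gamma_p$ converge to downward
vertical geodesics. Thus \eqref{f: decay} gives $v_\infty(y,t)\leq Ct^c\,v_\infty(y,1)$ for
$t\leq1/\e$. In particular, $v_\infty$ vanishes continuously on $\{t=0\}$.

By the Riesz decomposition theorem, $v_\infty$ is the sum of the Green potential of $\kappa t^2$
and a nonnegative harmonic function. The potential is finite, invariant under horizontal
translations and homogeneous of degree $2$. Hence it equals $c_1t^2$, with $c_1\geq0$. The
harmonic part vanishes continuously on $\{t=0\}$, so its representing measure is concentrated at
the point $\infty$. Hence it equals $c_2t^{n-1}$, with $c_2\geq0$. Since $c_1+c_2=1$, we get
$\partial_tv_\infty(0,1)=2c_1+(n-1)c_2\geq2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: coordinates}]
By Lemma~\ref{l: angular}, $|\Delta(\chi\Theta)|\leq Cs^{-1/2}$. In view of \eqref{f: barrier},
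the formula
\[
F=\chi\Theta+G\Delta(\chi\Theta)
\]
defines a map $F:M\to\BR^n$ with harmonic components, and
\begin{equation}\label{f: boundary values}
|F-\chi\Theta|\leq Cs^{-1/2}.
\end{equation}
We shall show that $dF$ is invertible everywhere when $\delta$ is small. Equivalently, none of
the functions $u=\langle F,\nu\rangle$, $|\nu|=1$, has a critical point.

We begin with points far from $o$. Set
\[
z=u-(1-v)\chi f .
\]
Then $z$ tends to $0$ at infinity and $|\Delta z|\leq C$ on $M$. Where $r\geq2$ we have
$\Delta v=-E$, so that
\[
\Delta z=-(\Delta f+fE)+v\,\Delta f+2\langle dv,df\rangle .
\]
By Lemma~\ref{l: angular}~(iii) and Lemma~\ref{l: potentials}~(i),
$|\Delta z|\leq C(\delta+v)(a+E)$ there.

Let $\eta$ in $(0,1/2)$ be a number to be chosen below. Take $R=R(n,\eta)\geq2$ such that
$v\leq\eta$ on $\{r\geq R\}$, and let $R'$ be given by Lemma~\ref{l: potentials}~(iii). Assume
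that $\delta\leq\min(\eta,1/R')$. Then
\[
|\Delta z|\leq C\eta\,(A+q)+C\,\One_{\{r\leq R\}}.
\]
The function $z+G\Delta z$ is harmonic and tends to $0$ at infinity, so it vanishes. Hence, by
Lemma~\ref{l: potentials},
\[
|z|+|\Delta z|\leq C\eta\,(a+v)\qquad\text{on }\{r\geq R'\}.
\]
By Lemma~\ref{l: angular}~(ii) and Lemma~\ref{l: potentials}~(i), $a+v$ varies by a bounded factor
on unit balls contained in $\{r\geq2\}$. Thus \eqref{f: gradient} gives
\begin{equation}\label{f: dz}
|dz|\leq C\eta\,(a+v)\qquad\text{on }\{r\geq R'+2\},
\end{equation}
with $C$ independent of $\eta$.

Set $R_1=\max(R_0,R'+2)$, and suppose that $du=0$ at a point where $r\geq R_1$. At that point
\[
(1-v)\,df-f\,dv+dz=0 .
\]
We evaluate this on $\partial_r$. Since $\partial_rf=0$, Lemma~\ref{l: monotone} gives
$|f|v\leq C|dz|$. The same identity, with $|dv|\leq Cv$ and $v\leq1/2$, then gives
$a\leq C|dz|$. If $|f|\geq1/2$, then $v\leq2|f|v$. If $|f|<1/2$, then
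$v\leq Cs^{-3/2}\leq Ca$ by Lemma~\ref{l: angular}~(i). In both cases, by \eqref{f: dz},
\[
a+v\leq C\big(a+|f|v\big)\leq C|dz|\leq C_2\,\eta\,(a+v),
\]
where $C_2$ depends only on $n$. We fix $\eta<1/C_2$. As $v>0$, this is a contradiction. Hence
$dF$ is invertible on $\{r\geq R_1\}$ for all sufficiently small $\delta$, and $R_1$ depends
only on $n$.

Next we consider $\{r\leq R_1\}$. Take any sequence of manifolds with $\delta_j\to0$, in
$\hg$-normal coordinates centred at $o$. A subsequence of the corresponding maps converges in
$C^1_{\rm loc}$ to a harmonic map $F_\infty:\BH^n\to\BR^n$ that satisfies
\eqref{f: boundary values}. By the maximum principle such a map is unique, and therefore
equivariant under the orthogonal group. So $F_\infty=\varphi(r)\Theta$, where $\varphi$ is
bounded, tends to $1$ at infinity, and solves
\[
(\sinh^{n-1}r\;\varphi')'=(n-1)\sinh^{n-3}r\;\varphi .
\]
The indicial roots at $0$ are $1$ and $1-n$. Thus $\varphi$ is a multiple of the solution
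$\varphi_0$ with $\varphi_0(0)=0$ and $\varphi_0'(0)=1$. The equation shows that $\varphi_0'>0$
on $[0,\infty)$, and the multiple is positive. Hence $dF_\infty$ is invertible everywhere. It
follows that $dF$ is invertible on $\{r\leq R_1\}$ once $\delta$ is smaller than a constant
depending only on $n$. We now fix $\delta$, and take $\varepsilon$ from
Lemma~\ref{l: smoothing}.

We have shown that $F$ is a local diffeomorphism. The function $|F|^2$ is subharmonic and tends
to $1$ at infinity, so $|F|\leq1$. Since $F$ is open, $|F|<1$. Thus $F$ is a proper local
diffeomorphism of $M$ into the open unit ball. It is therefore a covering map, and hence a
diffeomorphism.

Finally, $g$ and $\hg$ are bi-Lipschitz equivalent metrics of pinched negative curvature, so they
define the same compactification $\OV M$. The map $\Theta$ extends continuously to
$\OV M\setminus\{o\}$, and sends the sphere at infinity bijectively onto $\BS^{n-1}$. By
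\eqref{f: boundary values}, $F$ extends to a continuous bijection of the compact space $\OV M$
onto the closed ball, which is then a homeomorphism.
\end{proof}

\section{Density of bounded harmonic functions}\label{s: Runge}

In this section we use only the metric $g$, and we set $\rho=d(o,\cdot)$.

\begin{theorem}\label{t: Runge}
For every $n\geq3$ there exists $\varepsilon>0$ such that the following hold on every complete
simply connected Riemannian $n$-manifold satisfying \eqref{f: pinching}:
\begin{enumerate}
\item[(i)] if $u$ is harmonic outside a compact set and $u/G(o,\cdot)$ tends to $0$ at infinity,
then $u$ vanishes outside a compact set;
\item[(ii)] every harmonic function on $M$ is a locally uniform limit of harmonic functions
that are continuous on $\OV M$.
\end{enumerate}
\end{theorem}

The example $u=G(o,\cdot)$ shows that the decay assumed in (i) is sharp. We need a Carleman
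inequality that is valid down to exponents close to $(n-1)/2$. Its proof uses a Rellich identity
with errors controlled by the pinching, in the spirit of Donnelly and Xavier \cite{DX}. Norms
and inner products below are those of $L^2(M)$, and functions are real.

\begin{lemma}\label{l: Carleman}
Suppose that $\tau_0>(n-1)/2$. There exist positive $\varepsilon$, $R$ and $C$, depending only on
$n$ and $\tau_0$, such that, if \eqref{f: pinching} holds, then
\begin{equation}\label{f: Carleman}
\tau\|\e^{\tau\rho}\varphi\|+\|\e^{\tau\rho}d\varphi\|\leq C\,\|\e^{\tau\rho}\Delta\varphi\|
\end{equation}
for all $\tau\geq\tau_0$ and all $\varphi$ in $C_c^\infty(\{\rho>R\})$.
\end{lemma}

\begin{proof}
Set $h=n-1$ and $m=\Delta\rho-h$. By comparison, $\nabla^2\rho\geq g-d\rho^2$. Also, given
$\eta>0$, we have $0\leq m\leq\eta$ on $\{\rho>R\}$ if $\varepsilon$ is small and $R$ is large.
Write
\[
w=\e^{\tau\rho}\varphi,\qquad Bw=\partial_\rho w+\tfrac h2w,\qquad N^2=\|dw\|^2+\tau^2\|w\|^2 .
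\]
Then $\e^{\tau\rho}\Delta\varphi=Lw$, where $Lw=\Delta w+\tau^2w-2\tau Bw-\tau mw$. Integration by
parts gives
\begin{align*}
\langle Lw,w\rangle&=\tau^2\|w\|^2-\|dw\|^2,\\
-\langle\Delta w+\tau^2w,Bw\rangle
&=\int\nabla^2\rho(\nabla w,\nabla w)-\frac12\int m\,\big(|dw|^2-\tau^2w^2\big),\\
\|\partial_\rho w\|^2&=\|Bw\|^2+\int\Big(\frac{h^2}4+\frac{hm}2\Big)w^2 .
\end{align*}
Choose $\theta$ in $(0,1)$ with $\theta\tau_0^2>h^2/4$. Since
$\nabla^2\rho(\nabla w,\nabla w)\geq|dw|^2-(\partial_\rho w)^2$ and $\tau\geq1$, these identities
imply that
\[
\langle Lw,\theta w-Bw\rangle\geq(2\tau-1)\|Bw\|^2+(1-\theta)\|dw\|^2
+\Big(\theta\tau^2-\frac{h^2}4\Big)\|w\|^2-C\eta N^2 .
\]
For small $\eta$ the right hand side is at least $c_{\tau_0}N^2$. The left hand side is at most
$CN\|Lw\|$. Hence $N\leq C_{\tau_0}\|Lw\|$, and \eqref{f: Carleman} follows, because
$\e^{\tau\rho}d\varphi=dw-\tau w\,d\rho$.
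\end{proof}

By cutting off with functions of $\rho$, we may apply \eqref{f: Carleman} to every smooth
$\varphi$ supported in $\{\rho>R\}$ for which $\e^{\tau\rho}\varphi$, $\e^{\tau\rho}d\varphi$ and
$\e^{\tau\rho}\Delta\varphi$ are square integrable.

\begin{proof}[Proof of Theorem~\ref{t: Runge}]
First we prove (i). Write $G_o=G(o,\cdot)$. We start with the oscillation argument of
\cite[\S6]{AS}. Let $\gamma$ be a ray from $o$, and set $\gamma_j=\gamma(j\ell+\cdot)$ and
$\Gamma_j=\Gamma_{\pi/4}(\gamma_j)$. Then $\rho\geq j\ell$ on $\Gamma_j$. If $\ell$ is a large
absolute constant, triangle comparison with $\BH^2$ shows that
\[
\Gamma_{j+1}\subset\Gamma_{\pi/8}(\gamma_j)\setminus B(\gamma_j(0),1).
\]
There is $j_0$, independent of $\gamma$, such that $u$ is harmonic and $|u|\leq G_o$ on
$\{\rho>j_0\ell-1\}$. For $j\geq j_0$ let $m_j^-$ and $m_j^+$ be the infimum and the supremum of
$u/G_o$ on $\Gamma_j$. Each of $u-m_j^-G_o$ and $m_j^+G_o-u$ is either positive or identically
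zero on $\Gamma_j$. We compare them with $G_o$ by \eqref{f: BHP} and add the two resulting
inequalities. This gives
\[
m_{j+1}^+-m_{j+1}^-\leq(1-c)\,(m_j^+-m_j^-).
\]
By hypothesis, $m_j^-\leq0\leq m_j^+$. Using \eqref{f: Green}, we conclude that
\[
|u|\leq C_u\,\e^{-(n-1+\alpha)\rho}
\]
near infinity, where $\alpha>0$ depends only on $n$.

Set $\tau_0=(n-1+\alpha)/2$. Choose $\varepsilon<\alpha/(n-1)$ and $R$ as in
Lemma~\ref{l: Carleman}, and enlarge $R$ so that $R\geq 1$ and $u$ is harmonic on $\{\rho>R\}$.
Let $V$ be the product of $u$ and a smooth cutoff function that is supported in $\{\rho>R\}$ and
equals $1$ for $\rho\geq R+1$. Then $\Delta V$ is supported in $\{\rho\leq R+1\}$. Spheres of
radius $\rho$ have area at most $C\e^{(n-1)(1+\varepsilon)\rho}$, so $\e^{\tau_0\rho}V$ is in
$L^2$.

We now increase the exponent by means of bounded weights, following the scheme of Froese and
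Herbst \cite{FH}. Suppose that $\e^{\tau\rho}V\in L^2$ for some $\tau\geq\tau_0$. By
Caccioppoli's inequality, $\e^{\tau\rho}dV\in L^2$ too. For $b$ in $(0,1)$, the bounded functions
$\zeta_j=(\e^{-b\rho}+1/j)^{-1}$ satisfy $|d\zeta_j|+|\Delta\zeta_j|\leq Cb\,\zeta_j$ on
$\{\rho>R\}$. Applying \eqref{f: Carleman} to $\zeta_jV$, we see that the finite quantity
\[
N_j=\|\e^{\tau\rho}\zeta_jV\|+\|\e^{\tau\rho}\zeta_j\,dV\|
\]
satisfies $N_j\leq C\|\e^{\tau\rho}\zeta_j\Delta V\|+CbN_j$, with $C$ independent of $\tau$, $b$
and $j$. Fix $b$ so that $Cb\leq1/2$, and let $j\to\infty$. We obtain
$\e^{(\tau+b)\rho}V\in L^2$. By induction $\e^{\tau\rho}V\in L^2$ for every $\tau$, and
\eqref{f: Carleman} gives
\[
\tau\|\e^{\tau\rho}V\|\leq C\,\e^{\tau(R+1)}\|\Delta V\|\qquad(\tau\geq\tau_0).
\]
Letting $\tau\to\infty$, we find that $u=V=0$ on $\{\rho>R+1\}$.

To prove (ii), let $\mu$ be a signed measure on a closed ball that annihilates all the functions
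\eqref{f: Poisson}. The continuous function $\xi\mapsto\int k(x,\xi)\,d\mu(x)$ vanishes
$\omega$-almost everywhere, and hence everywhere. Its value at $\xi$ is the limit of $G\mu/G_o$
at $\xi$. Since $\OV M$ is compact, $G\mu/G_o$ tends to $0$ at infinity. By (i), $G\mu$ has
compact support. Consequently, for every harmonic function $u$ on $M$,
\[
\int u\,d\mu=-\langle\Delta G\mu,u\rangle=-\langle G\mu,\Delta u\rangle=0
\]
in the sense of distributions. By the Hahn--Banach theorem, $u$ is a uniform limit on the ball of
functions of the form \eqref{f: Poisson}. As the ball is arbitrary, (ii) follows.
\end{proof}

\end{document}
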